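\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dv}{\operatorname{div}}

\title{Bochner--Riesz and local smoothing estimates for arbitrary polynomials over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the characteristic function of any algebraic hypersurface in an $n$-dimensional space over a finite field is an $L^p$ Fourier multiplier for $\frac{2n}{n+1}<p<\frac{2n}{n-1}$, with a bound depending only on $n$, $p$ and the degree. This is the full Bochner--Riesz range. It is sharp for the paraboloid, and no hypothesis on the curvature or the characteristic is needed. We also prove the weak-type endpoint, the analogue of Stein's square function conjecture, and the sharp local smoothing estimate for every polynomial dispersion relation. By transference, the set of solutions of any Diophantine equation is a multiplier on $L^p(\T^n)$ in the same range. The proofs combine the polynomial method with the hard Lefschetz theorem.
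\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{2020 Mathematics Subject Classification. 42B15, 42B10, 14C17}}

\section{Introduction}

The restriction problem belongs to a hierarchy of questions in Euclidean harmonic analysis. Above it lies the Bochner--Riesz problem, which asks for the $L^p$ norm of a multiplier concentrated near a hypersurface in $\mathbb{R}^n$ and has critical exponent $\frac{2n}{n-1}$. Above it too lie the local smoothing problems, which ask how much a dispersive flow gains in $L^p$ when averaged in time. See \cite{C, R, T} for implications among these problems, and \cite{O} for a recently announced solution of the Bochner--Riesz problem in three dimensions.

Mockenhaupt and Tao \cite{MT} carried the restriction problem over to finite fields, and solved it for the parabola. For the three-dimensional paraboloid with $-1$ not a square, they obtained $L^2\to L^r$ extension estimates for $r>18/5$, the conjectured range being $r\geq 3$. Lewko and Lewko \cite{LL} reached $r=18/5$ by a bilinear argument. Over prime fields the range was then extended to $r\geq 32/9$ \cite{RS}, to $r>176/51$ \cite{L1}, and to $r>10/3$ \cite{L2, MX}. Sharp $L^2$ estimates in even dimensions appear in \cite{IKL, L1, PX}. In dimensions $n\geq 3$ all of these exponents exceed $\frac{2n}{n-1}$, and so they bound the corresponding multiplier only by a positive power of the field size. For $n \geq 3$ we know of no published uniform bound for the multiplier of the paraboloid at any $p\neq 2$.

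Here we treat the two stronger problems directly, in every dimension and for every polynomial. Let $F$ be a field with $q$ elements, of any characteristic, and let $e$ be a non-principal additive character of $F$. We give $F^n$ the counting measure, denote the dual space by $F_*^n$, and set
\[\hat g(\xi):=\sum_{x\in F^n}g(x)e(-x\cdot\xi),\qquad f^\vee(x):=q^{-n}\sum_{\xi\in F_*^n}f(\xi)e(x\cdot\xi).\]
We write $\|g\|_p$ for the $L^p$ norm and $\|g\|_{p,1}:=\int_0^\infty|\{|g|>s\}|^{1/p}\,ds$ for the Lorentz norm. The notation $X\ll Y$ means $X\leq CY$, where $C$ depends only on $n$ and on any subscripts.

Fix a polynomial $Q\in F[\xi_1,\dots,\xi_n]$ of degree $k\geq 1$. For $\lambda,t\in F$ we define
\[\Pi_\lambda g:=(\chi_{\{Q=\lambda\}}\hat g)^\vee,\qquad U_tg:=(e(tQ)\hat g)^\vee.\]
The projection $\Pi_\lambda$ is the Bochner--Riesz operator of the hypersurface $\{Q=\lambda\}$, and $U_t$ is the unitary flow with dispersion relation $Q$. Our main results are as follows.

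\begin{theorem}\label{thm:BR}
Let $n\geq 2$ and $r=\frac{2n}{n-1}$. For every $F$, $Q$ and $g$,
\[\Big\|\Big(\sum_{\lambda\in F}|\Pi_\lambda g|^2\Big)^{1/2}\Big\|_r\ll k^{1/2}\|g\|_{r,1}.\]
Consequently this square function is bounded on $L^p$ for $2\leq p<r$. Each $\Pi_\lambda$ is bounded on $L^p$ for $\frac{2n}{n+1}<p<\frac{2n}{n-1}$ and is of weak type at $p=\frac{2n}{n+1}$. The bounds depend only on $n$, $k$ and $p$.
\end{theorem}

Taking products and complements, we see that every Boolean combination of boundedly many equations of bounded degree is a multiplier in the same open range. The square function is the analogue of Stein's, and it dominates the maximal operator $\sup_\lambda|\Pi_\lambda g|$.

\begin{theorem}\label{thm:LS}
Let $n\geq 1$ and $r=2+\frac2n$. For every $F$, $Q$ and $g$,
\[\Big(\frac1q\sum_{t\in F}\|U_tg\|_r^r\Big)^{1/r}\ll k^{1/2}\|g\|_{r,1}.\]
Consequently $\frac1q\sum_t\|U_tg\|_p^p\ll_{k,p}\|g\|_p^p$ for $2\leq p<r$.
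\end{theorem}

Neither value of $r$ can be increased, as quadratic examples show (Section \ref{sec:sharp}). The classical hierarchy is visible here: the case $Q=\xi\cdot\xi$ of Theorem \ref{thm:LS} contains the extension estimate for the paraboloid in $F_*^d$ at the critical exponent $\frac{2d}{d-1}$. Since no power of $q$ or of $\log q$ is lost, both theorems pass to the torus.

\begin{theorem}\label{thm:torus}
Let $n\geq2$ and let $Q\in\mathbb{Z}[\xi_1,\dots,\xi_n]$ have degree $k\geq1$. The characteristic function of $\{\xi\in\mathbb{Z}^n:Q(\xi)=0\}$ is a Fourier multiplier on $L^p(\T^n)$ for $\frac{2n}{n+1}<p<\frac{2n}{n-1}$. The square function of the level sets of $Q$ is bounded on $L^p(\T^n)$ for $2\leq p<\frac{2n}{n-1}$. For $2\leq p<2+\frac2n$,
\[\Big\|\sum_{\xi\in\mathbb{Z}^n}\hat g(\xi)e^{2\pi i(x\cdot\xi+tQ(\xi))}\Big\|_{L^p(\T^{n+1})}\ll_{k,p}\|g\|_{L^p(\T^n)}.\]
All of the bounds depend only on $n$, $k$ and $p$.
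\end{theorem}

For circles the multiplier bound goes back to Zygmund \cite{Z}. For spheres in higher dimensions, decoupling \cite{BD} gives it with the loss of an arbitrarily small power of the radius. That critical finite field estimates would transfer to the torus without loss was pointed out in \cite{L1}.

All three theorems come from one $L^2$ estimate. Let $\bar F$ be an algebraic closure of $F$, and let $m_P(y)$ be the order of vanishing of a polynomial $P$ at $y$.

\begin{theorem}\label{thm:weighted}
Let $P\in\bar F[x_1,\dots,x_n,t]$ be a nonzero polynomial of degree $D$. If $P(x,0)\neq0$ for every $x$ in the support of $g$, then
\[\sum_{(x,t)\in F^{n+1}}m_P(x,t)\,|U_tg(x)|^2\leq kD\,\|g\|_2^2.\]
\end{theorem}

This is a B\'ezout theorem for waves. A particle which moves along a line, and starts outside $\{P=0\}$, meets that hypersurface at most $D$ times. Theorem \ref{thm:weighted} says that a wave does the same, up to the factor $k$.

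To prove it, we encode $\hat g$ in the coefficients of an algebraic cycle on an Artin--Schreier cover, similar to the varieties of Deligne and Lusztig \cite{DL}. The support hypothesis makes the cycle primitive, and its self-intersection number is the difference between the two sides of the inequality. As in Weil's proof of the Riemann hypothesis for curves, it remains to know the sign of that number. The sign is a non-strict case of Grothendieck's standard conjecture of Hodge type \cite{G}. We know of no published reference that covers our varieties, so in Section 2 we derive what we need from the hard Lefschetz theorem. (For Hermitian varieties, Harashita \cite{H} obtains this positivity from an eigenvalue computation.) Section 3 proves Theorem \ref{thm:weighted}. In Section 4 we choose $P$ by Dvir's polynomial method \cite{Dv}, with multiplicities as in \cite{DKSS} and random translations as in \cite{EOT}.

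We do not prove strong-type estimates at the critical exponents themselves. For varieties of higher codimension we obtain only the range that holds for hypersurfaces.

\section{A Positivity Theorem for Primitive Classes}

Varieties in this section are integral and projective over $\bar F$. We write $H^*$ for \'etale cohomology and $IH^*$ for intersection cohomology, with coefficients in $\bar\Q_\ell$ and with Tate twists ignored. We place $IH^*(X)$ in degrees $0$ to $2\dim X$. It is a module over $H^*(X)$, and it satisfies the K\"unneth and projective bundle formulas. A \emph{divisor class} is a rational combination of first Chern classes of line bundles.

\begin{proposition}\label{prop:pos}
Let $Y$ be a variety of dimension $2n\geq2$ with an ample class $h$. Let $\alpha\in H^{2n}(Y)$ be a polynomial in divisor classes with rational coefficients. If $h\alpha=0$ in $H^*(Y)$, then $(-1)^n\int_Y\alpha^2\geq0$.
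\end{proposition}

The only deep input is the hard Lefschetz theorem of Deligne and Gabber (\cite{De}, \cite[5.3.2 and 5.4.10]{BBD}): \emph{if $h$ is ample on a variety $X$, then $h^j:IH^{\dim X-j}(X)\to IH^{\dim X+j}(X)$ is bijective for every $j\geq 0$.} We need two lemmas. The first is well known, and the argument is that of Bloch and Gieseker \cite{BG}.

\begin{lemma}\label{lem:mixed}
If $M_1,\dots,M_\kappa$ are ample classes on $X$, then multiplication by $M_1\cdots M_\kappa$ is injective on $IH^{\dim X-\kappa}(X)$.
\end{lemma}

\begin{proof}
After scaling, the $M_i$ are line bundles. On the bundle $X'$ of rank one quotients of $\bigoplus M_i$, the tautological class $\zeta$ is ample and $\prod(\zeta-M_i)=0$. We write this relation as $\zeta R(\zeta)=\pm M_1\cdots M_\kappa$, where $R$ is monic of degree $\kappa-1$. If $v\neq0$ is killed by $M_1\cdots M_\kappa$, then $R(\zeta)v$ is a nonzero class of degree $\dim X'-1$ killed by $\zeta$. This contradicts the hard Lefschetz theorem.
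\end{proof}

\begin{lemma}\label{lem:argument}
Let $\mathcal D$ be a $\Q$-vector space of divisor classes on $X$ which contains an ample class. Let $\mathbb K\subset\bar\Q_\ell$ be an imaginary quadratic field, viewed also as a subfield of $\mathbb C$. Let $\kappa\geq1$, $0\neq v\in IH^{\dim X-\kappa}(X)$ and $v'\in IH^{\dim X+\kappa}(X)$. Suppose that
\[M_1\cdots M_\kappa v=\phi(M_1,\dots,M_\kappa)v'\qquad(M_i\in\mathcal D)\]
for a multilinear map $\phi:\mathcal D^\kappa\to\mathbb K$, and that any product of more than $\kappa$ elements of $\mathcal D$ kills $v$. Then all values of $\phi$ lie on one real line through the origin of $\mathbb C$.
\end{lemma}

\begin{proof}
Suppose not. Ample classes span $\mathcal D$, so the values of $\phi$ on ample tuples do not lie on one such line. These values are nonzero by Lemma \ref{lem:mixed}. Changing one entry at a time, we find a tuple $\Theta$ of $\kappa-1$ ample classes and two ample classes $M',M''$ such that $\phi':=\phi(\Theta,M')$ and $\phi'':=\phi(\Theta,M'')$ have a non-real ratio.

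We pass to $X^N$, using a subscript $i$ for pullback from the $i$th factor. Any product of $N\kappa$ elements of $\bigoplus_i\mathcal D_i$ sends $v^{\otimes N}$ to $\Psi\cdot(v')^{\otimes N}$, where $\Psi$ is multilinear with values in $\mathbb K$. Indeed, when the product is expanded, only the terms which give exactly $\kappa$ classes to each factor survive.

As the first $N\kappa-1$ arguments of $\Psi$ we take the entries of $\Theta_1,\dots,\Theta_N$ and the classes $M'_i+M''_{i+1}$ for $1\leq i<N$. As the last we take $M'_j$. Just one term survives, namely the one using $M'_i$ for $i<j$ and $M''_{i+1}$ for $i\geq j$. Hence
\[\Psi=(\phi')^j(\phi'')^{N-j}\qquad(1\leq j\leq N).\]
Since $\phi'/\phi''$ is not real, for large $N$ the convex hull of these $N$ numbers contains $0$ in its interior.

All of the arguments above are nef. We make them ample by adding to each the same small rational multiple of $\sum_iM'_i$. The $N$ values still lie in $\mathbb K\cong\Q^2$, and their convex hull still contains $0$. So some rational convex combination of them vanishes. Taking that combination in the last argument gives $N\kappa$ ample classes whose product kills $v^{\otimes N}$. This contradicts Lemma \ref{lem:mixed}.
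\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
The space $H^{4n}(Y)$ is one-dimensional, so $\alpha^2=ch^{2n}$ with $c\in\Q$. We suppose that $(-1)^nc<0$ and contradict Lemma \ref{lem:argument}.

We first realize $\alpha$ by a vector bundle. For a line bundle $\mathcal L$, the class $c_1(\mathcal L)=\log\ch(\mathcal L)$ is a rational polynomial in $\ch(\mathcal L)$. After multiplying $\alpha$ by a positive integer, we therefore have $\alpha=\ch(\mathcal E')-\ch(\mathcal E'')$ for two vector bundles $\mathcal E',\mathcal E''$. For suitable $j$ there is a surjection $\OO(-jh)^\rho\to\mathcal E''$, with kernel $\mathcal E'''$, and we may take $\rho\geq n$. Since $h\alpha=0$, the bundle $\mathcal E:=(\mathcal E'\oplus\mathcal E''')\otimes\OO(jh)$ satisfies
\[\ch(\mathcal E)=\rho+\alpha\exp(jh)=\rho+\alpha.\]
On $W:=Y^{n+1}$ we set $L:=\sum_ih_i$ and $A:=\sum_i\alpha_i$. The bundle $\bigoplus_i\mathcal E_i$ has rank $R:=(n+1)\rho$ and Chern character $R+A$. Let $X\to W$ be its bundle of rank one quotients, with tautological class $\zeta$. By Newton's identities,
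\begin{equation}\label{eq:relation}
\zeta^R=(n-1)!\,A\zeta^{R-n}+\sum_{2\leq j\leq R/n}u_jA^j\zeta^{R-jn}\qquad\text{for some }u_j\in\Q.
\end{equation}

Next we construct $v$. Let $V$ be the span of $1,h,\dots,h^{2n},\alpha$. Since $c\neq0$, each nonzero homogeneous element of $V$ has a multiple equal to $h^{2n}$, which is nonzero in $IH^*(Y)$. So $V$ embeds in $IH^*(Y)$, and $\bigwedge^{n+1}V\subset V^{\otimes(n+1)}$ embeds in $IH^*(W)$. We give $V$ the nondegenerate symmetric form
\[\langle h^i,h^j\rangle=(-1)^i\delta_{i+j,2n},\qquad\langle h^i,\alpha\rangle=0,\qquad\langle\alpha,\alpha\rangle=-c.\]
Multiplication by $h$ and multiplication by $\alpha$ are skew for this form. Thus $L$ and $A$ act on $\bigwedge^{n+1}V$ as elements of $\mathfrak{so}(V)$. As $\dim V=2n+2$, this representation is the direct sum of two subrepresentations, spanned by the Pl\"ucker vectors of the two families of maximal isotropic subspaces.

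Choose $\theta$ with $\theta^2=(-1)^n/c<0$, and let $\mathbb K:=\Q(\theta)$. The vectors
\[v:=1\wedge h\wedge\dots\wedge h^{n-1}\wedge(h^n+\theta\alpha),\qquad w_\pm:=(h^n\pm\theta\alpha)\wedge h^{n+1}\wedge\dots\wedge h^{2n}\]
are Pl\"ucker vectors of maximal isotropic subspaces. With $\kappa_0:=n(n+1)$, the degree of $v$ is $\dim W-\kappa_0$. The vectors $w_\pm$ span the part of $\bigwedge^{n+1}V$ of highest degree, which is $\dim W+\kappa_0$. Their subspaces meet in codimension one, so they belong to opposite families. Let $w$ be the one in the family of $v$.

Give $L$ weight $1$ and $A$ weight $n$. It follows that a monomial in $L,A$ of weight $\kappa_0$ sends $v$ into $\mathbb Kw$, and that a monomial of greater weight kills $v$. The multiple of $w$ can be read from the coefficient of $h^n\wedge\dots\wedge h^{2n}$. The operator $L$ preserves the span of the wedges containing $\alpha$. It acts on an increasing wedge of powers of $h$ by raising one exponent in all possible ways. Modulo wedges containing $\alpha$, we have $Av=\theta c\cdot1\wedge\dots\wedge h^{n-1}\wedge h^{2n}$. Therefore
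\begin{equation}\label{eq:values}
L^{\kappa_0}v=N_1w,\qquad L^{\kappa_0-n}Av=\theta cN_2w
\end{equation}
for positive integers $N_1,N_2$.

Finally, on $X$ we take $\mathcal D:=\Q\zeta+\Q L$, $\kappa:=\kappa_0+R-1$ and $v':=\zeta^{R-1}w$. By (\ref{eq:relation}), a form of degree $j$ in $\zeta,L$ equals $\sum_{i<R}\Phi_i(L,A)\zeta^i$, where $\Phi_i$ has weight $j-i$. So it sends $v$ into $\mathbb Kv'$ if $j=\kappa$, and it kills $v$ if $j>\kappa$. The hypotheses of Lemma \ref{lem:argument} hold. However, (\ref{eq:relation}) and (\ref{eq:values}) give
\[\zeta^{R-1}L^{\kappa_0}v=N_1v',\qquad\zeta^{R-1+n}L^{\kappa_0-n}v=(n-1)!\,\theta cN_2v'.\]
The first coefficient is real, the second is purely imaginary, and neither is zero. This is the desired contradiction.
\end{proof}

\section{A Weighted Estimate on Algebraic Hypersurfaces}

\subsection{An Incidence Lemma}

Let $S\subset\A^{n+1}$ be the graph $\{(\xi,Q(\xi))\}$, and let $\Sigma:=S(F)\times F$. We say that $H=(\eta,c)\in\Sigma$ and $(y,s)\in F^{n+1}\times F$ are \emph{incident}, and write $H\sim(y,s)$, if $c+y\cdot\eta=s$.

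\begin{lemma}\label{lem:incidence}
Let $P\in\bar F[y_1,\dots,y_{n+1}]$ be nonzero of degree $D$. Let $G:F^{n+1}\times F\to\mathbb C$ have sum zero, and suppose that $G(y,s)=0$ whenever $P(y)=0$. Define
\[f(H):=\sum_{(y,s):\,H\sim(y,s)}G(y,s),\qquad u(y,s):=\sum_{H:\,H\sim(y,s)}f(H).\]
Then
\[\sum_{y,s}m_P(y)|u(y,s)|^2\leq kDq^n\sum_{H\in\Sigma}|f(H)|^2.\]
\end{lemma}

\begin{proof}
We may assume that $D\geq1$. By separating real and imaginary parts, and by continuity, we may also assume that $G$ takes rational values. Note that $\sum_Hf(H)=q^n\sum G=0$. We will use the following fact several times.
\begin{itemize}
\item[$(*)$] If a cohomology class vanishes on the zero set of a section of a line bundle, then its product with the first Chern class of that bundle is zero.
\end{itemize}
Indeed, on a projective scheme such a class comes from the compactly supported cohomology of the complement of the zero set, and the bundle is trivial there.

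\medskip\noindent\emph{The variety.} Let $T\subset\PP^{n+2}$ be the closure of $S\times\A^1$, with coordinates $(\tau:\eta:c)$ and hyperplane class $b$. It is the cone over the projective closure $\bar S$, which is integral of degree $k$. Thus $T$ is integral of dimension $n+1$, and it is smooth where $\tau\neq0$. The $n+2$ forms
\[\mathbf v:=(\eta_1^q-\tau^{q-1}\eta_1,\ \dots,\ \eta_{n+1}^q-\tau^{q-1}\eta_{n+1},\ c^q-\tau^{q-1}c)\]
have no common zero with $\tau=0$, and on $T$ they cut out the reduced set $\Sigma$. Let $\tilde T$ be the blow-up of $T$ at $\Sigma$, with exceptional divisors $E_H\cong\PP^n$. We set $E:=\sum_HE_H$ and $z:=qb-E$. Then $\mathbf v$ defines a surjection $\OO^{n+2}\to\OO(z)$ on $\tilde T$. Its kernel $\mathcal V$ has rank $n+1$ and total Chern class $(1+z)^{-1}$.

For $(y,s)\in F^{n+1}\times F$, let $\Delta_{y,s}\subset\tilde T$ be the strict transform of the hyperplane section $\{c+y\cdot\eta=s\tau\}$. It is isomorphic to the blow-up of $\bar S$ at $S(F)$, so it is integral, and its class is
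\begin{equation}\label{eq:Delta}
\Delta_{y,s}=b-\sum_{H\sim(y,s)}E_H.
\end{equation}
Write $\hat y:=(y,1)$. Since $y$ is rational over $F$, we have $\hat y\cdot\mathbf v=\prod_{s\in F}(c+y\cdot\eta-s\tau)$. Hence
\begin{equation}\label{eq:split}
\text{the section }\hat y\cdot\mathbf v\text{ of }\OO(z)\text{ has divisor }\sum_{s\in F}\Delta_{y,s}.
\end{equation}

Let $\mathcal X\subset\PP^{n+1}\times\tilde T$ be the bundle of lines in $\mathcal V$, and let $a$ be the hyperplane class of $\PP^{n+1}$. Then $\mathcal X$ is an integral divisor of class $a+z$ and dimension $2n+1$. In affine coordinates, away from $\Sigma$, its equation is
\begin{equation}\label{eq:AS}
c^q-c+\sum_iy_i(\eta_i^q-\eta_i)=0,
\end{equation}
so there it is \'etale over $\A^{n+1}\times S$. Let $\mathcal Z\subset\mathcal X$ be the divisor of the homogenization of $P$, which has class $Da$. Let $Y_j$ be its components not contained in $\{\tau=0\}$, with multiplicities $m_j$. They have dimension $2n$. From now on we omit pullbacks from the notation.

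\medskip\noindent\emph{The cycle.} Let $\gamma(a,z):=\sum_{i=0}^n(-z)^ia^{n-i}$. For $\sigma\in\Q$ we define a form of degree $n-1$ and a class of codimension $n$ by
\[\beta_\sigma(a,z):=\frac{\gamma(a,z)-\gamma(-\sigma z,z)}{a+\sigma z},\qquad\alpha_\sigma:=\beta_\sigma(a,z)\sum_Hf(H)E_H.\]
In particular $\beta_0=\sum_{i=0}^{n-1}(-z)^ia^{n-1-i}$.

\begin{claim}\label{cl:primitive}
We have $(a+\sigma z)\alpha_\sigma=0$ in $H^*(\mathcal Z)$, and $\sum_jm_j\int_{Y_j}\alpha_0^2=(-1)^nD\sum_Hf(H)^2$.
\end{claim}

\begin{proof}[Proof of Claim]
Each $z^nE_H$ is the class of a point of $\tilde T$. Since $\sum f(H)=0$, the term $\gamma(-\sigma z,z)$ contributes nothing to $(a+\sigma z)\alpha_\sigma$. Using (\ref{eq:Delta}) and $\sum G=0$, we obtain
\[(a+\sigma z)\alpha_\sigma=\gamma\sum_Hf(H)E_H=-\sum_{y,s}G(y,s)\,\gamma\,\Delta_{y,s}.\]
Only points with $P(y)\neq0$ occur in this sum. By (\ref{eq:split}), $\hat y$ is a nowhere vanishing section of $\mathcal V$ over $\Delta_{y,s}$. On $\mathcal Z$ the tautological line is never spanned by $\hat y$, because $P(y)\neq0$. So on the part of $\mathcal Z$ above $\Delta_{y,s}$, that line gives a nowhere vanishing section of the rank $n$ bundle $(\mathcal V/\OO\hat y)\otimes\OO(a)$. The top Chern class of this bundle is $\gamma$. Hence $\gamma$ vanishes there, and $\gamma\Delta_{y,s}=0$ by $(*)$.

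For the second assertion, $\alpha_0$ vanishes on any component of $\mathcal Z$ inside $\{\tau=0\}$. The $E_H$ are disjoint, and $E_H$ restricts to $-z$ on itself. Also $z(a+z)\beta_0=za^n$ on $\PP^{n+1}\times E_H$. The sum in question is therefore
\[D\int_{\mathcal X}a\alpha_0^2=-D\sum_Hf(H)^2\int_{\PP^{n+1}\times E_H}a^{n+1}z\beta_0=(-1)^nD\sum_Hf(H)^2.\qedhere\]
\end{proof}

\noindent\emph{A second blow-up.} In the rest of the proof, $y$ ranges over the zeros of $P$ in $F^{n+1}$. Let $\mathfrak m_y$ be the ideal on $\mathcal X$ generated by the ideal of the point $\hat y\in\PP^{n+1}$. Let $\delta_{y,s}$ be a local equation of $\Delta_{y,s}$, and define ideal sheaves
\[I_{y,s}:=\mathfrak m_y+(\tau^{q-1}\delta_{y,s}),\qquad I'_{y,s}:=I_{y,s}+(\tau^q).\]
Let $\mathcal X'\to\mathcal X$ be the blow-up of the product of all the $\mathfrak m_y$, $I_{y,s}$ and $I'_{y,s}$. On $\mathcal X'$ these ideals define Cartier divisors $A_y$, $B_{y,s}$ and $B'_{y,s}$. The divisor $K_{y,s}:=B_{y,s}-B'_{y,s}$ is effective. By (\ref{eq:split}), the fibre of $\mathcal X$ over $\hat y$ is $\{\hat y\}\times\bigcup_s\Delta_{y,s}$, which has dimension $n$. So each $Y_j$ has a strict transform $Y'_j$. We abbreviate $\sum_jm_j\int_{Y'_j}$ to $\int$, and set $\zeta_y:=-A_y$ and $\pi:=b^n/k$. On $\Delta_{y,s}$ the class $\pi$ is that of a point.

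\begin{claim}\label{cl:local}
The following statements hold.
\begin{enumerate}
\item[(i)] The $K_{y,s}$ are pairwise disjoint, and $K_{y,s}$ lies over $\{\hat y\}\times\Delta_{y,s}$. Near $K_{y,s}$ we have $B_{y,s}=A_y$, while $B_{y,s'}$ for $s'\neq s$ and all the $B'_{y,s'}$ equal $q\dv\tau$. In particular $K_{y,s}$ restricts to $-\zeta_y-qb$ on itself.
\item[(ii)] On $\{\tau\neq0\}$ we have $B'_{y,s}=0$, $B_{y,s}=K_{y,s}$ and $A_y=\sum_sK_{y,s}$.
\item[(iii)] On $K_{y,s}\cap Y'_j$ we have $\zeta_y^n=0$. Moreover $\int K_{y,s}\,\pi\,\zeta_y^{n-1}=m_P(y)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
We work in the local ring of $\mathcal X'$ at a point of $K_{y,s}$. This is a domain, with maximal ideal $\mathfrak n$. There $I_{y,s}\subset\mathfrak nI'_{y,s}$, so $I'_{y,s}=(\tau^q)$ by Nakayama's lemma. Thus $\mathfrak m_y\subset\tau^q\mathfrak n$ and $\delta_{y,s}\in\tau\mathfrak n$. In particular the point lies over $\{\hat y\}\times\Delta_{y,s}$.

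For $s'\neq s$, the function $\delta_{y,s'}$ is a unit times $\tau$. If $\tau$ is a unit, this holds because $\Delta_{y,s}$ and $\Delta_{y,s'}$ meet only in $\{\tau=0\}$. Otherwise it follows from $\delta_{y,s'}=\delta_{y,s}+(s-s')\tau$. The equation of $\mathcal X$ and (\ref{eq:split}) show that $\prod_{s'\in F}\delta_{y,s'}\in\mathfrak m_y$. So $\tau^{q-1}\delta_{y,s}\in\mathfrak m_y$, and $I_{y,s}=\mathfrak m_y$. We also get $I_{y,s'}=I'_{y,s'}=(\tau^q)$ for $s'\neq s$. This proves (i).

Where $\tau\neq0$ the ideal $I'_{y,s}$ is trivial, and every point over $\hat y$ lies on some $B_{y,s}$. So (ii) follows from (i).

The variety $\mathcal X'$ maps to the blow-up of $\PP^{n+1}$ at $\hat y$. This map sends $K_{y,s}$ into the exceptional $\PP^n$, whose hyperplane class pulls back to $\zeta_y$. It sends $K_{y,s}\cap Y'_j$ into the projectivized tangent cone $C$ of $\{P=0\}$ at $y$. As $\dim C=n-1$, we get $\zeta_y^n=0$.

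To compute the intersection number, we push the cycle $K_{y,s}\cdot\sum m_jY'_j$ forward to $\PP^n\times\Delta_{y,s}$. Components which do not dominate $\Delta_{y,s}$ are killed by $\pi$. Over a general point of $\Delta_{y,s}$, the \'etale description (\ref{eq:AS}) identifies the cycle with $C\times\Delta_{y,s}$, where $C$ is counted as a divisor of degree $m_P(y)$. This proves (iii).
\end{proof}

\noindent\emph{The polarization.} For successively large integers $M_1$ and $M_2$, the class
\[h_1:=M_2(a+M_1b-E)-\sum_yA_y-\sum_{y,s}(B_{y,s}+B'_{y,s})\]
is ample on $\mathcal X'$. For large $M_3$ the class $M_3a-\sum_yA_y$ is nef, being the pullback of an ample class on a blow-up of $\PP^{n+1}$. So for every rational $\epsilon>0$ the class
\[h:=M_3a-\sum_yA_y+qb+\epsilon h_1\]
is ample. We set $\nu:=1+2\epsilon$ and $\sigma:=\epsilon M_2/(M_3+\epsilon M_2)$. By Claim \ref{cl:local}(ii), $h$ agrees with $(M_3+\epsilon M_2)(a+\sigma z)-\nu\sum K_{y,s}$ up to divisors supported in $\{\tau=0\}$. Such divisors are disjoint from the $E_H$, so they kill $\alpha_\sigma$. Claim \ref{cl:primitive} now gives
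\begin{equation}\label{eq:halpha}
h\alpha_\sigma=-\nu\sum_{y,s}K_{y,s}\alpha_\sigma\qquad\text{in }H^*(Y'_j).
\end{equation}

We cancel the right side by a local correction. By Claim \ref{cl:local}(i), on $K_{y,s}$ we have $a=0$ and $h=\nu\zeta_y+\omega$, where
\[\omega:=qb+\epsilon\big(M_2(M_1b-E)-(2q-1)qb\big).\]
There $\alpha_\sigma$ is pulled back from the top cohomology of the integral variety $\Delta_{y,s}$. So it equals $u_\sigma(y,s)\pi$, where
\[u_\sigma(y,s):=\int_{\Delta_{y,s}}\beta_\sigma(0,z)\sum_Hf(H)E_H,\qquad u_0(y,s)=(-1)^{n-1}u(y,s).\]
For small $\epsilon\geq0$ we define
\[\psi_{y,s}:=\Big(\int_{\Delta_{y,s}}\omega^n\Big)^{-1}\sum_{i=0}^{n-1}(-\nu\zeta_y)^i\omega^{n-1-i},\qquad\alpha:=\alpha_\sigma+\nu\sum_{y,s}u_\sigma(y,s)K_{y,s}\psi_{y,s}.\]
The denominator equals $kq^n$ at $\epsilon=0$, so this makes sense. On $K_{y,s}\cap Y'_j$ we have $\zeta_y^n=0$, and hence $h\psi_{y,s}=\pi$. By (\ref{eq:halpha}) and $(*)$,
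\[h\alpha=\nu\sum_{y,s}K_{y,s}\big(u_\sigma(y,s)h\psi_{y,s}-\alpha_\sigma\big)=0\qquad\text{in }H^*(Y'_j).\]
Applying Proposition \ref{prop:pos} to each $Y'_j$, we find that $(-1)^n\int\alpha^2\geq0$ for all small rational $\epsilon>0$.

By continuity the same inequality holds at $\epsilon=0$. In that case $K_{y,s}$ restricts to $-h$ on itself, so $K_{y,s}\psi_{y,s}$ restricts to $-\pi$ on $K_{y,s}\cap Y'_j$. Also $\pi\psi_{y,s}=\pi(-\zeta_y)^{n-1}/(kq^n)$ there. Expanding the square and using both claims, we get
\begin{align*}
\int\alpha^2&=\int\alpha_0^2+(2-1)\sum_{y,s}u(y,s)^2\int K_{y,s}\,\pi\,\psi_{y,s}\\
&=(-1)^n\Big(D\sum_Hf(H)^2-\frac1{kq^n}\sum_{y,s}m_P(y)u(y,s)^2\Big).
\end{align*}
The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weighted}}

\begin{proof}
We write $y=(x,t)$. Let $G(y,s):=g(x)e(-s)$ when $t=0$, and $G(y,s):=0$ otherwise. This function has sum zero and vanishes where $P$ does. In the notation of Lemma \ref{lem:incidence}, with $\eta=(\xi,Q(\xi))$,
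\[f(\eta,c)=e(-c)\hat g(\xi),\qquad u(y,s)=e(-s)\,q^n\,U_tg(x).\]
By Plancherel's theorem $\sum|f|^2=q^{n+1}\|g\|_2^2$. The lemma therefore reads
\[q^{2n+1}\sum_{x,t}m_P(x,t)|U_tg(x)|^2\leq kDq^{2n+1}\|g\|_2^2.\qedhere\]
\end{proof}

\section{Bochner--Riesz and Local Smoothing Theorems in All Dimensions}

\subsection{A Combinatorial Lemma}

We treat the two problems together. Let $w\geq0$ be a weight on $F^n\times F$ of one of two kinds:
\begin{enumerate}
\item[(a)] $w(x,t)$ does not depend on $t$. In this case we set $N:=n$.
\item[(b)] $w(x,0)=0$ for all $x$. In this case we set $N:=n+1$.
\end{enumerate}
In either case $w$ is a function of $N$ variables, and $\|w\|_N$ denotes its norm in $L^N(F^N)$.

\begin{lemma}\label{lem:comb}
If $N\geq2$, $\Omega\subset F^n$ and $|g|\leq\chi_\Omega$, then
\[\sum_{x,t}w(x,t)|U_tg(x)|^2\ll k\,q^{n/N}\|w\|_N|\Omega|^{1-1/N}.\]
\end{lemma}

\begin{proof}
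We may assume that $\Omega$ is not empty. By continuity and scaling, we may assume that $w$ takes integer values and is not identically zero. We will find $\Omega'\subset\Omega$ with $|\Omega'|\geq|\Omega|/2$ such that every $g'$ supported in $\Omega'$ satisfies
\begin{equation}\label{eq:half}
\sum_{x,t}w(x,t)|U_tg'(x)|^2\ll k\,(q^n/|\Omega|)^{1/N}\|w\|_N\|g'\|_2^2.
\end{equation}
This suffices. Indeed, we may repeat the selection in $\Omega\setminus\Omega'$, and so on. The $j$th piece of $g$ then obeys the asserted bound with $2^{-j}|\Omega|$ in place of $|\Omega|$. The triangle inequality in $L^2(w)$ leaves a convergent geometric series.

Let $J:=\lceil q^n/|\Omega|\rceil$, so that $q^n\leq J|\Omega|\leq2q^n$. For independent uniform $x_1,\dots,x_J\in F^n$, the expected value of $\|\sum_i\chi_{\Omega+x_i}\|_2^2$ is at most $J|\Omega|+J^2|\Omega|^2q^{-n}$. We fix a choice with
\begin{equation}\label{eq:overlap}
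\Big\|\sum_i\chi_{\Omega+x_i}\Big\|_2^2\leq6q^n.
\end{equation}
The weight $w'(x,t):=\max_iw(x-x_i,t)$ satisfies $\|w'\|_N\leq J^{1/N}\|w\|_N$.

Vanishing to order $m$ at a point of $F^N$ imposes $\binom{m+N-1}N\leq m^N$ linear conditions on a polynomial. Counting dimensions gives a nonzero polynomial $P$ in $N$ variables with $m_P\geq w'$ and with degree at most
\[D:=\lceil N\|w'\|_N\rceil\ll(q^n/|\Omega|)^{1/N}\|w\|_N.\]
In case (a) we regard $P$ as a polynomial in $(x,t)$. In case (b) we divide $P$ by the largest power of $t$ that divides it, which does not change its multiplicities where $t\neq0$. In both cases $P(x,0)$ is now a nonzero polynomial in $x$.

By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the multiplicities of a nonzero polynomial of degree at most $D$ at the points of $F^n$ sum to at most $Dq^{n-1}$. Restriction to $t=0$ does not decrease multiplicities. So the set $\mathcal B:=\{x:m_P(x,0)>24D/q\}$ has at most $q^n/24$ elements. By (\ref{eq:overlap}) and the Cauchy--Schwarz inequality,
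\[\sum_i|\mathcal B\cap(\Omega+x_i)|\leq q^n/2\leq J|\Omega|/2.\]
Hence $|\mathcal B\cap(\Omega+x_i)|\leq|\Omega|/2$ for some $i$. After translating $P$ by $x_i$, we have $m_P\geq w$, and the set
\[\Omega':=\{x\in\Omega:m_P(x,0)\leq\mu\},\qquad\mu:=\lfloor24D/q\rfloor,\]
contains at least half of $\Omega$.

For each $x\in\Omega'$, some Hasse derivative of $P$ of order at most $\mu$ is nonzero at $(x,0)$. Since $\bar F$ is infinite, some $\bar F$-linear combination $P_1$ of these derivatives is nonzero on all of $\Omega'\times\{0\}$. It has degree at most $D$, and $m_{P_1}\geq w-\mu$. For $g'$ supported in $\Omega'$, Theorem \ref{thm:weighted} and the unitarity of $U_t$ give
\[\sum_{x,t}w|U_tg'|^2\leq\sum_{x,t}(m_{P_1}+\mu)|U_tg'|^2\leq(kD+\mu q)\|g'\|_2^2\leq(k+24)D\|g'\|_2^2.\]
This is (\ref{eq:half}).
\end{proof}

\subsection{Proof of Theorems \ref{thm:BR} and \ref{thm:LS}}

\begin{proof}
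In both theorems $r=\frac{2N}{N-1}$, where $N=n$ for the first and $N=n+1$ for the second. Thus $N$ is the exponent conjugate to $r/2$. By splitting $g$ according to the dyadic size of $|g|$, it is enough to prove the two main inequalities for $|g|\leq\chi_\Omega$, with $|\Omega|^{1/r}$ in place of $\|g\|_{r,1}$.

Since $U_t=\sum_\lambda e(t\lambda)\Pi_\lambda$, we have $\sum_t|U_tg|^2=q\sum_\lambda|\Pi_\lambda g|^2$ pointwise. Case (a) of Lemma \ref{lem:comb} becomes
\[\sum_xw(x)\sum_\lambda|\Pi_\lambda g(x)|^2\ll k\|w\|_n|\Omega|^{2/r}.\]
Taking the supremum over $w$ gives the inequality of Theorem \ref{thm:BR}.

In the same way, case (b) gives
\[\Big(\sum_{t\neq0}\|U_tg\|_r^r\Big)^{2/r}\ll k\,(q|\Omega|)^{2/r}.\]
The omitted term is $\|U_0g\|_r^r\leq|\Omega|$, so the inequality of Theorem \ref{thm:LS} follows.

The maps $g\mapsto(\Pi_\lambda g)_\lambda$ and $g\mapsto(U_tg)_t$ are isometries on $L^2$, the second with normalized measure in $t$. The Marcinkiewicz interpolation theorem gives the bounds for $2\leq p<r$. Each $\Pi_\lambda$ is self-adjoint, so the bounds for $p<2$ follow by duality. In particular, the dual of the bound $L^{r,1}\to L^r$ is the weak-type estimate at $\frac{2n}{n+1}$.
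\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}

\begin{proof}
It suffices to consider a trigonometric polynomial $g$, with frequencies in a finite set $\Gamma\subset\mathbb Z^n$. Let $q$ be a prime so large that $Q$ has degree $k$ modulo $q$, and that reduction modulo $q$ is injective on $\Gamma$ and on $Q(\Gamma)\cup\{0\}$. We take $F=\mathbb Z/q\mathbb Z$, $e(s)=e^{2\pi is/q}$ and $g_q(x):=g(x/q)$.

The nonzero functions $\Pi_\lambda g_q$ are the samples at the points $x/q$ of the projections of $g$ to the level sets of $Q$. Likewise $U_tg_q(x)$ is the value of the periodic flow at $(x/q,t/q)$. After division by $q^n$, the $p$th powers of the $L^p$ inequalities in Theorems \ref{thm:BR} and \ref{thm:LS} are therefore inequalities between Riemann sums of fixed continuous functions. We let $q\to\infty$.
\end{proof}

\subsection{Sharpness and the Paraboloid}\label{sec:sharp}

Let $q$ be odd, and let $\delta$ be the unit mass at the origin. For $Q=\xi_n-\xi_1^2-\dots-\xi_{n-1}^2$, evaluating Gauss sums gives $|\Pi_0\delta(x)|=q^{-(n+1)/2}$ whenever $x_n\neq0$. So $\|\Pi_0\delta\|_p$ is unbounded as $q\to\infty$ if $p<\frac{2n}{n+1}$. By duality, $\Pi_0$ is not uniformly bounded for $p>\frac{2n}{n-1}$ either.

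Now let $Q=\xi\cdot\xi$. The function $g=U_{-1}\delta$ has constant modulus $q^{-n/2}$, and $U_1g=\delta$. The $L^p$ estimate in Theorem \ref{thm:LS} thus requires $q^{-1}\ll_p q^{n-np/2}$, that is, $p\leq2+\frac2n$.

Finally we record how Theorem \ref{thm:LS} implies a restriction estimate, by the pseudo-conformal identity used in \cite{C, MT, R}. We regard $g$ as a function on the paraboloid $\mathcal P=\{(\xi,\xi\cdot\xi)\}\subset F_*^{n+1}$, which carries the normalized counting measure $d\sigma$. Its extension is $(g\,d\sigma)^\vee(y):=q^{-n}\sum_{\eta\in\mathcal P}g(\eta)e(y\cdot\eta)$. Completing the square shows that
\[|U_tg(x)|=q^{n/2}\Big|(g\,d\sigma)^\vee\Big(\frac x{2t},-\frac1{4t}\Big)\Big|\qquad(t\neq0).\]
Let $r=2+\frac2n$, so that $nr/2=n+1$. By Theorem \ref{thm:LS}, the sum of $|(g\,d\sigma)^\vee|^r$ over $y_{n+1}\neq0$ is $\ll q^{-n}\|g\|_{r,1}^r$. On the hyperplane $y_{n+1}=0$ the $L^r$ norm is at most the $L^2$ norm, which equals $\|g\|_{L^2(\mathcal P,d\sigma)}$. With $d=n+1$, we conclude that
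\[\|(g\,d\sigma)^\vee\|_{L^{2d/(d-1)}(F^d)}\ll_p\|g\|_{L^p(\mathcal P,d\sigma)}\qquad\text{for every }p>\frac{2d}{d-1}.\]

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers. Ast\'erisque 100 (1982).

\bibitem{BG} S. Bloch and D. Gieseker, The positivity of the Chern classes of an ample vector bundle. Invent. Math. 12 (1971), 112--117.

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture. Ann. of Math. 182 (2015), 351--389.

\bibitem{C} A. Carbery, Restriction implies Bochner--Riesz for paraboloids. Math. Proc. Cambridge Philos. Soc. 111 (1992), 525--529.

\bibitem{De} P. Deligne, La conjecture de Weil, II. Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields. Ann. of Math. 103 (1976), 103--161.

\bibitem{Dv} Z. Dvir, On the size of Kakeya sets in finite fields. J. Amer. Math. Soc. 22 (2009), 1093--1097.

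\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{EOT} J. Ellenberg, R. Oberlin and T. Tao, The Kakeya set and maximal conjectures for algebraic varieties over finite fields. Mathematika 56 (2010), 1--25.

\bibitem{G} A. Grothendieck, Standard conjectures on algebraic cycles. Algebraic Geometry (Bombay, 1968), 193--199, Oxford Univ. Press, 1969.

\bibitem{H} S. Harashita, An explicit form of the standard conjecture of Hodge type for Hermitian varieties, with $p$-adic applications. arXiv:2610.01731.

\bibitem{IKL} A. Iosevich, D. Koh and M. Lewko, Finite field restriction estimates for the paraboloid in high even dimensions. arXiv:1712.05549.

\bibitem{LL} A. Lewko and M. Lewko, Endpoint restriction estimates for the paraboloid over finite fields. arXiv:1009.3080.

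\bibitem{L1} M. Lewko, A bilinear approach to the finite field restriction problem, II. arXiv:2606.22882.

\bibitem{L2} M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023.

\bibitem{MX} C. Miao and R. Xie, The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190.

\bibitem{MT} G. Mockenhaupt and T. Tao, Restriction and Kakeya phenomena for finite fields. Duke Math. J. 121 (2004), 35--74.

\bibitem{O} OpenAI, Bochner--Riesz multipliers in three dimensions. Preprint (2026), github.com/openai/math.

\bibitem{PX} T. Pham and B. Xue, Sharp spherical extension theorem in $\mathbb F_q^{2m}$ and applications. arXiv:2609.39876.

\bibitem{R} K. Rogers, A local smoothing estimate for the Schr\"odinger equation. Adv. Math. 219 (2008), 2105--2122.

\bibitem{RS} M. Rudnev and I. Shkredov, On the restriction problem for discrete paraboloid in lower dimensions. Adv. Math. 339 (2018), 657--671.

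\bibitem{T} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture. Duke Math. J. 96 (1999), 363--375.

\bibitem{Z} A. Zygmund, On Fourier coefficients and transforms of functions of two variables. Studia Math. 50 (1974), 189--201.

\end{thebibliography}
\end{document}
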